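\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\VV}{\mathbb V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\coker}{coker}
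\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Kos}{Kos}

\begin{document}

\title{The components of the deformation space of the vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $n$, the irreducible components of the deformation
space of the $n$-vertex, the cone over a cycle of $n$ lines, in
characteristic zero. Up to a smooth factor this space has finite dimension.
For $n\ge5$ it has $1+\binom{2n-10}{n}$ components, and exactly one of them
is a smoothing component. The others are generically non-reduced linear
spaces, indexed by partial triangulations of the $n$-gon. In particular, any
two smoothings of the vertex belong to one irreducible family.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{The main theorems}
We work over a field $\kk$ of characteristic zero. Fix $n\ge4$, read
indices modulo $n$, and put
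\[
A=\kk[[x_1,\dots,x_n]]/I,\qquad
I=(x_px_q\mid q\ne p-1,\,p,\,p+1).
\]
The germ $\VV_n=\Spec A$, a cycle of $n$ coordinate planes, is the
\emph{$n$-vertex}. It is the most degenerate of the Gorenstein semi-log
canonical surface singularities of multiplicity $n$, and it is the
singularity of a Stanley--Reisner surface at a vertex of valence $n$.

The vertex has a great many smoothings. Each smooth projective toric surface
with $n$ boundary divisors gives one, by Mumford's construction. More
generally, Gross, Hacking and Keel \cite[Theorem 0.1]{GHK15} construct one
from each \emph{Looijenga pair} of length $n$, that is, each rational surface
$Y$ with an anticanonical cycle $D=D_1+\dots+D_n$. The problem we solve is to
find the irreducible components of the deformation space of $\VV_n$, and to
say on which of them the smoothings lie.

For $n\le5$ there are no obstructions. For $n=6$ the base is, up to a smooth
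factor, the cone over $\PP^1\times\PP^2$; see Stevens \cite{St98} and Altmann
and Christophersen \cite{AC10}. We know of no earlier description of the
components for general $n$. More attention has gone to the cusps, which are
among the deformations of $\VV_n$. Looijenga's conjecture, proved in
\cite{GHK15} and \cite{E18}, says which cusps are smoothable. A cusp can have
arbitrarily many smoothing components \cite{EF21}; see \cite{SC26} for recent
work on these, and \cite{Ji26} for smoothings of degenerate cusps.

The singularity of $\VV_n$ is not isolated, and its space $T^1$ of first
order deformations has infinite dimension. So we first say what we mean by
its deformation space. Let $\fn\subset A$ be the maximal ideal and $T^2$ the
obstruction space. A \emph{base} is a complete Noetherian local $\kk$-algebra
$R$ with residue field $\kk$. We write $R=P/J$, where $(P,\fm)$ is a power
series ring and $J\subset\fm^2$.

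\begin{definition}\label{def:versal}
A deformation of $A$ over a base $R=P/J$ is \emph{$m$-versal} if the
Kodaira--Spencer map $(\fm/\fm^2)^*\to T^1/\fn^mT^1$ is surjective and the
obstruction map $(J/\fm J)^*\to T^2$ is injective.
\end{definition}

The definition makes sense for any singularity. If $\fn^mT^1=0$, it is the
usual criterion for formal versality. The \emph{codimension} of a component
of $\Spec R$ will mean its codimension in $\Spec P$. Adjoining variables to
$R$ does not change it.

\begin{theorem}\label{thm:main}
Let $n\ge5$ and $m\ge n-4$. Every deformation of $\VV_n$ over a base is
induced from an $m$-versal one. Up to adjoining power series variables, the
base $R$ of an $m$-versal deformation depends only on $n$. The irreducible
components of $\Spec R$ are as follows.
\begin{enumerate}
\item There is exactly one generically reduced component $S$. It has
codimension $2n-10$.
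\item For each $d$ with $10\le d\le n$ there are exactly
$\binom{2n-d-1}{n-1}$ generically non-reduced components of codimension
$2n-d$.
\end{enumerate}
There are no others. The total number is $1+\binom{2n-10}{n}$.
\end{theorem}

Thus the deformation space is irreducible if and only if $n\le9$. For
$n=10,11,12$ it has $2,13,92$ components.

The components in (2) can be written down. A \emph{dissection of degree $d$}
of the $n$-gon, where $3\le d\le n$, is an inscribed $d$-gon together with a
triangulation of its complement by diagonals. For a dissection $\tau$, let
$c_i(\tau)$ be the number of triangles of this triangulation at the vertex
$i$, increased by $2$ if $i$ is a vertex of the $d$-gon.

\begin{theorem}\label{thm:linear}
Let $n\ge5$ and $m\ge2n$. There is an $m$-versal deformation of $\VV_n$ with
$P=\kk[[t_{i,k}\mid i\in\ZZ/n,\ 1\le k\le m]]$, given to first order by
$x_{i-1}x_{i+1}=\sum_kt_{i,k}x_i^k$, whose components other than $S$ are the
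linear spaces
\[
L_\tau=V\bigl(t_{i,k}\mid k<c_i(\tau)\bigr),
\]
where $\tau$ runs over the dissections of degree at least $10$.
\end{theorem}

A \emph{smoothing} is a deformation over a base which is a domain, such that
the ideal of the relative singular locus contains a non-zero element of the
base. Our third result is that $S$ is the only smoothing component.

\begin{theorem}\label{thm:smoothing}
Let $n\ge5$ and $m\ge n-4$.
\begin{enumerate}
\item If a smoothing of $\VV_n$ is induced from an $m$-versal deformation,
then its base maps into $S$, and does not map into any other component.
\item Any finite set of smoothings of $\VV_n$ is induced from a single
deformation whose base is a domain.
\end{enumerate}
\end{theorem}

In particular, the mirror families of any two Looijenga pairs of length $n$
lie in one irreducible family of deformations of $\VV_n$, whatever the
self-intersections of their boundary curves.

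\subsection{The mirror dictionary}
The answer has an interpretation in terms of rational surfaces. It is
informal, and the proofs do not use it.

In the mirror family of $(Y,D)$, the plane $(x_{i-1},x_i)$ is joined to the
plane $(x_i,x_{i+1})$ by an equation with leading terms
$x_{i-1}x_{i+1}=z^{[D_i]}x_i^{-D_i^2}$. So the coordinate $t_{i,k}$ stands
for a boundary curve with $D_i^2=-k$. If every $x_i$ has weight one, then
$t_{i,k}$ has weight $2-k=-K_Y\cdot D_i$.

We shall see that a component on which some coordinate of positive weight is
non-zero contains one of the axes $t_{i,1}$. This is the counterpart of the
existence of a $K_Y$-negative extremal ray. Along such an axis $\VV_n$
deforms to $\VV_{n-1}$, which corresponds to contracting a $(-1)$-curve of
the boundary. A sequence of such contractions may stop at a cycle of $d$
curves of self-intersection $-2$. The numbers $-c_i(\tau)$ are the
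self-intersections obtained from this cycle by blowing up nodes. The cycle is
anticanonical on some rational surface exactly when $d\le9$, and the extra
components occur for the remaining values of $d$.

\subsection{Outline of the proof}
In \S\ref{sec:finite} we reduce to finite dimension. By a linkage argument,
every class in $\fn^{n-4}T^1$ extends over every deformation of $\VV_n$. Such
classes give vector fields on an $m$-versal base, and so account only for a
smooth factor. They also allow us to prove the form of openness of versality
that we need, by the d\'evissage of Artin \cite{A74} and Flenner \cite{F81}.
The idea that the base of a non-isolated singularity should be studied up to
smooth factors goes back to de Jong and van Straten \cite{JS90}.

In \S\ref{sec:homog} we choose a family which is homogeneous for the
$\ZZ^n$-grading of $A$. Nakayama's lemma and the Borel fixed point theorem
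show that every component, with at most one exception, contains an axis
$t_{i,1}$. This use of weights is in the tradition of Pinkham \cite{P74};
compare also \cite{Je19}. Near such an axis the base is the deformation space
of $\VV_{n-1}$, embedded with two additional equations. Whether the exception
occurs is decided by the known deformation theory of cones over elliptic
curves.

In \S\ref{sec:proofs} we conclude by induction on $n$. Triangulations enter
much as they do in the work of Christophersen \cite{C91} and Stevens
\cite{St91} on cyclic quotient singularities.

\subsection{Further directions}
We do not treat the other degenerate cusps. Their automorphism tori are
smaller, and the reduction to a coordinate axis is not available. We also do
not decide whether every smoothing of $\VV_n$ is itself induced from the
mirror family of a Looijenga pair. Finally, we use characteristic zero to
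integrate vector fields, and the question in positive characteristic is left
open.

\section{Basics}

\subsection{The Kodaira--Spencer maps}\label{sec:KS}
A deformation of $A$ over $R=P/J$ is a flat $R$-algebra $\cA=R[[x]]/\cI$ such
that $\cI$ reduces to $I$. Flatness is equivalent to the lifting of all
relations among the generators of $I$. Deformations over $R_1$ and $R_2$ glue
to a deformation over the base $R_1\times_\kk R_2$: one adds the two
perturbations of the equations and of the relations.

Let $M$ be a finite $R$-module. Write $D^0(M)$ and $D^1(M)$ for the kernel
and cokernel of
\[
\Der_\kk(P,M)\longrightarrow\Hom_P(J,M).
\]
Thus $D^0(M)=\Der_\kk(R,M)$, $D^0(\kk)=(\fm/\fm^2)^*$ and
$D^1(\kk)=(J/\fm J)^*$. Choose a finite free $R[[x]]$-module $E$ mapping onto
$\cI$, with kernel $\Rel$, and let $\Kos\subset\Rel$ be generated by the
Koszul relations. With $N=\cA\otimes_RM$, put
\begin{align*}
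T^1(M)&=\coker\bigl(\Der_R(R[[x]],N)\to\Hom(\cI,N)\bigr),\\
T^2(M)&=\coker\bigl(\Hom(E,N)\to\Hom(\Rel/\Kos,N)\bigr).
\end{align*}
These are finite $\cA$-modules, independent of the presentation, and
$T^i(\kk)=T^i$. There are natural $R$-linear maps
\[
\kappa^0\colon D^0(M)\to T^1(M),\qquad \kappa^1\colon D^1(M)\to T^2(M).
\]
The first applies a derivation to the coefficients of the equations. For the
second, lift the equations and a relation among them to $P[[x]]$. The lifted
relation evaluates to an element of $JP[[x]]$, to which one applies the given
map $J\to M$.

We use the following standard facts; see \cite{LS67}, \cite{A74}, \cite{F81}.
\begin{itemize}
\item[(F1)] A short exact sequence $0\to M'\to M\to M''\to0$ gives long exact
sequences, with connecting maps $\partial\colon D^0(M'')\to D^1(M')$ and
$\partial\colon T^1(M'')\to T^2(M')$. The second map is $\cA$-linear, and
$\kappa^1\partial=\pm\partial\kappa^0$.
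\item[(F2)] If $M$ is a base which is finite over $R$, then $T^i(M)$ can be
computed from the induced deformation over $M$. The module $T^2(M)$ vanishes
at every prime where the ideal of that deformation is generated by a regular
sequence.
\item[(F3)] Let $\fm J\subset J'\subset J$. The deformation lifts to $P/J'$
if and only if $\kappa^1(\varphi)=0$ for every $\varphi\in D^1(\kk)$ which
vanishes on $J'$.
\end{itemize}

\subsection{The cotangent cohomology of the vertex}
Give $x_i$ the degree $e_i\in\ZZ^n$. The \emph{weight} of a degree is the sum
of its coordinates. The graded ring $\kk[x]/I$ is Gorenstein with
$a$-invariant $0$, and it is a local complete intersection away from the
origin. We need the following computation of Altmann and Christophersen.

\begin{proposition}[\cite{AC04}; see also \cite{AC10}]\label{prop:AC}
For $n\ge5$ we have $T^1=\bigoplus_i\kk[[x_i]]\phi_i$. Here $\phi_i$ sends
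$x_{i-1}x_{i+1}$ to $x_i$ and the other monomial generators of $I$ to zero,
and $x_j\phi_i=0$ in $T^1$ for $j\ne i$.

For $n\ge4$ the space $T^2$ has finite dimension, and is concentrated in the
degrees $-e_p-e_q$ with $p,q$ at cyclic distance at least $3$. In particular
$T^2=0$ for $n=4,5$.
\end{proposition}

\subsection{Dissections}
We call $i$ an \emph{ear} of a dissection $\tau$ if $c_i(\tau)=1$. This means
that $\{i-1,i,i+1\}$ is a triangle of the triangulation. Every dissection of
degree $d<n$ has an ear. Removing that triangle is a bijection from the
dissections of the $n$-gon of degree $d$ with ear $i$ to the dissections of
the $(n-1)$-gon of degree $d$. It lowers $c_{i-1}$ and $c_{i+1}$ by one.

\begin{lemma}\label{lem:dissections}
Let $\tau$ be a dissection of the $n$-gon of degree $d$.
\begin{enumerate}
\item $\sum_i(c_i(\tau)-1)=2n-d$.
\item There are positive integers $a_i$ with
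$a_{i-1}+a_{i+1}=c_i(\tau)a_i$ for all $i$.
\item If $\tau'$ is a dissection with $c_i(\tau')\le c_i(\tau)$ for all $i$,
then $\tau'=\tau$.
\item The number of dissections of degree $d$ is $\binom{2n-d-1}{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There are $n-d$ triangles, so $\sum c_i=2d+3(n-d)$.

(2) If $d=n$, take all $a_i=1$. When an ear $i$ is added, put
$a_i=a_{i-1}+a_{i+1}$ and keep the other values.

(3) Take $a$ and $a'$ as in (2) for $\tau$ and $\tau'$. Then
\[
\sum_i\bigl(c_i(\tau)-c_i(\tau')\bigr)a_ia_i'
=\sum_i(a_{i-1}+a_{i+1})a'_i-\sum_i a_i(a'_{i-1}+a'_{i+1})=0,
\]
so $c(\tau)=c(\tau')$. Removing ears one at a time recovers $\tau$ from
$c(\tau)$.

(4) Let $C(z)=\sum C_jz^j$ be the Catalan series. A side of the $d$-gon which
spans $j$ edges of the $n$-gon cuts off a region with $C_{j-1}$
triangulations. Marking a vertex of the $d$-gon, we find the number
\[
\frac nd\,[z^n](zC(z))^d=\frac nd\cdot\frac{d}{2n-d}\binom{2n-d}{n}
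=\binom{2n-d-1}{n-1}.\qedhere
\]
\end{proof}

\section{Reduction to finite dimension}\label{sec:finite}

In this section $n\ge5$.

\subsection{Existence}

\begin{proposition}\label{prop:exist}
Given $m$ and a deformation of $\VV_n$ over a base $R_0$, there is an
$m$-versal deformation over a base $R$ which induces the given one by a
surjection $R\to R_0$.
\end{proposition}

\begin{proof}
The space $T^1/\fn^mT^1$ has finite dimension. After gluing with a first
order deformation, we may assume that the Kodaira--Spencer map of
$R_0=P/J_0$ onto it is surjective. Given a deformation over $P/J_q$, let
$J_{q+1}\subset J_q$ be the intersection of the kernels of those
$\varphi\in\Hom_P(J_q,\kk)$ with $\kappa^1(\varphi)=0$. By (F3) we may choose
a lift of the deformation to $P/J_{q+1}$.

Put $J=\bigcap J_q$ and $R=P/J$. By Chevalley's lemma, for each $r$ we have
$J_q\subset J+\fm^r$ when $q\gg0$. So the equations and their relations
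converge, and define a deformation over $R$.

Suppose $\varphi\in\Hom_P(J,\kk)$ and $\kappa^1(\varphi)=0$. By Artin--Rees,
choose $r\ge2$ with $J\cap\fm^r\subset\fm J$. Extend $\varphi$ to
$\psi\colon J+\fm^r\to\kk$ by zero on $\fm^r$, and take $q$ with
$J_q\subset J+\fm^r$. The classes $\kappa^1(\psi|_{J_q})$ and
$\kappa^1(\varphi)$ can be computed from the same lifts of the equations and
relations to $P[[x]]$, so they are equal. Hence $\psi$ vanishes on
$J_{q+1}\supset J$, and $\varphi=0$.
\end{proof}

\subsection{Classes of high order}

\begin{lemma}\label{lem:lift}
For every deformation of $\VV_n$ over a base $R$, the image of
$T^1(R)\to T^1$ contains $\fn^{n-4}T^1$.
\end{lemma}

\begin{proof}
Let $g=(g_1,\dots,g_{n-2})$ be general quadrics in $I$. They form a regular
sequence, and they generate $I$ at each of the $n$ coordinate points of
$\PP^{n-1}$. The complete intersection $C=\kk[x]/(g)$ has $a$-invariant
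$n-4$. Hence
\[
((g):I)/(g)=\Hom_C(\kk[x]/I,C)
\]
is generated by one form $h_0$ of degree $n-4$. This form does not vanish at
any coordinate point, so it contains each $x_i^{n-4}$ with non-zero
coefficient. By Proposition \ref{prop:AC}, $h_0T^1=\fn^{n-4}T^1$.

Lift $g$ to a sequence $G$ in $\cI$. This is again regular, and
$\cC=R[[x]]/(G)$ is flat over $R$. Now $A$ is a maximal Cohen--Macaulay
module over the Gorenstein ring $\widehat C$, so
$\Ext^j_{\widehat C}(A,\widehat C)=0$ for $j>0$. It follows that
$\Hom_\cC(\cA,\cC)\to\Hom_{\widehat C}(A,\widehat C)$ is surjective. So $h_0$
lifts to $h\in R[[x]]$ with $h\cI\subset(G)$.

We claim that $h$ annihilates $T^2(M)$ for every $M$. Generate $\cI$ by $G$
and further elements $F_j$. Let $r_j$ be a relation expressing $hF_j$ in
terms of $G$. Let $r$ be any relation, with coefficient $b_j$ on $F_j$. Then
$hr-\sum b_jr_j$ is a relation among the members of $G$, so it lies in
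$\Kos$. For $\psi\in\Hom(\Rel/\Kos,N)$ we get
$h\psi(r)=\sum b_j\psi(r_j)$. The right side is a linear function of
$r\in E$, which proves the claim.

Let $\partial\colon T^1\to T^2(\fm R)$ be the connecting map. For
$\xi\in T^1$ we have $\partial(h_0\xi)=h\,\partial\xi=0$, so $h_0\xi$ lifts.
\end{proof}

\begin{proposition}\label{prop:inj}
For an $m$-versal deformation of $\VV_n$ with $m\ge n-4$, the map
$\kappa^1\colon D^1(M)\to T^2(M)$ is injective for every finite $R$-module
$M$.
\end{proposition}

\begin{proof}
Suppose first that $M$ has finite length. Choose an exact sequence
$0\to M'\to M\to\kk\to0$, and assume the result for $M'$. Let
$\eta\in D^1(M)$ with $\kappa^1\eta=0$. The image of $\eta$ in $D^1(\kk)$ is
zero, by $m$-versality. So $\eta$ comes from some $\eta'\in D^1(M')$, and
$\kappa^1\eta'=\partial\xi$ for some $\xi\in T^1$. Write
$\xi=\kappa^0v+\zeta$ with $\zeta\in\fn^mT^1$. The map $R\to\kk$ factors
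through $M$, so $\partial\zeta=0$ by Lemma \ref{lem:lift}. Then
$\kappa^1\eta'=\pm\kappa^1\partial v$. Hence $\eta'=\pm\partial v$ and
$\eta=0$.

For general $M$, an element of the kernel now maps to zero in
$D^1(M/\fm^rM)$ for all $r$. Choose $s$ generators of $J$, so that
$\Hom(J,M)\subset M^s$. The image of $\Der_\kk(P,M)$ is closed in $M^s$ for
the $\fm$-adic topology, so the element is zero.
\end{proof}

\begin{corollary}\label{cor:regular}
In the situation of Proposition \ref{prop:inj}, let $\fp$ be a prime of $R$.
If the fibre of $\Spec\cA$ over $\fp$ is locally cut out by a regular
sequence, then $R_\fp$ is regular.
\end{corollary}

\begin{proof}
By (F2), $T^2(R/\fp)_\fp=0$. Hence $D^1(R/\fp)_\fp=0$. This says that the
differentials of a minimal set of generators of $J_\fp$ are linearly
independent at $\fp$. So these generators are part of a regular system of
parameters of $P_\fp$.
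\end{proof}

\subsection{Uniqueness of the base}

\begin{proposition}\label{prop:unique}
The bases of any two $(n-4)$-versal deformations of $\VV_n$ become isomorphic
after adjoining finitely many power series variables to each.
\end{proposition}

\begin{proof}
Glue the two deformations and apply Proposition \ref{prop:exist}. This
reduces us to two $(n-4)$-versal deformations, one induced from the other by
a surjection $\pi\colon\widetilde R\to R$. Choose $s_1,\dots,s_r\in\ker\pi$
giving a basis of the kernel of $\pi$ on cotangent spaces. Choose tangent
vectors $v_j$ of $\widetilde R$ with $v_j(s_l)=\delta_{jl}$. After
subtracting tangent vectors of $R$, we may assume that
$\kappa^0v_j\in\fn^{n-4}T^1$.

Apply (F1) to the surjection $\widetilde R\to\kk$. Lemma \ref{lem:lift} gives
$\partial\kappa^0v_j=0$, and then Proposition \ref{prop:inj} gives
$\partial v_j=0$. So $v_j$ lifts to a derivation $\theta_j$ of
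$\widetilde R$, and the matrix $(\theta_js_l)$ is invertible. For a complete
local ring containing $\mathbb Q$, this implies
$\widetilde R\cong R_1[[s_1,\dots,s_r]]$ with
$R_1=\widetilde R/(s_1,\dots,s_r)$, by Zariski's lemma
\cite[Theorem 2]{L65}.

The surjection $R_1\to R$ is an isomorphism on cotangent spaces, so we can
write $R_1=P/J_1$ and $R=P/J$ with $J_1\subset J\subset\fm^2$. If $J_1\ne J$,
some non-zero $\varphi\in\Hom_P(J,\kk)$ vanishes on $J_1$. Then
$\kappa^1\varphi=0$ by (F3), which is impossible. So $R_1=R$.
\end{proof}

\subsection{Moving along an arc}\label{sec:arc}
Let $\rho\colon R\to\kk[[t]]$ be a non-constant local homomorphism, and put
$K=\kk((t))$. Let $R^\rho$ be the completed local ring of $R[[t]]$ at the
kernel of $R[[t]]\to\kk[[t]]$. If $P=\kk[[u_1,\dots,u_s]]$, then
\[
R^\rho=P^\rho/JP^\rho,\qquad
P^\rho=K[[u_1-\rho(u_1),\dots,u_s-\rho(u_s)]].
\]
So $R^\rho$ is a base over the field $K$, although $JP^\rho$ may have linear
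terms. The maps $P\to P^\rho$ and $R\to R^\rho$ are regular homomorphisms,
because complete local rings are excellent. This has the following
consequence.
\begin{itemize}
\item[(F4)] Each component of $\Spec R^\rho$ dominates a component of
$\Spec R$ containing the arc, and each component containing the arc occurs in
this way. Their codimensions in $\Spec P^\rho$ and $\Spec P$ agree. One is
generically reduced if and only if the other is.
\end{itemize}

Let $\cB=\kk[[t,x]]/\rho(\cI)$ be the deformation induced by $\rho$. We call
$\rho$ \emph{centred} if $\rho(\cI)\subset(x)$, and $\rho(\cI)$ is generated
by a regular sequence at every prime of $\cB[t^{-1}]$ other than $(x)$. In
this case $R^\rho[[x]]/\cI$ is a deformation over $R^\rho$ of
\[
A^\rho=K[[x]]/\rho(\cI).
\]

\begin{proposition}\label{prop:open}
Let $\cA$ be an $(n-4+e)$-versal deformation of $\VV_n$, with $e\ge0$, and
let $\rho$ be a centred arc. Then the deformation of $A^\rho$ over $R^\rho$
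is $e$-versal.
\end{proposition}

\begin{proof}
Regard $M=\kk[[t]]$ as a finite $R$-module. The presentation of $R^\rho$
above identifies its tangent space with $D^0(M)[t^{-1}]$, and the source of
its obstruction map with $D^1(M)[t^{-1}]$. The map $\kk[[t,x]]\to K[[x]]$ is
flat, so (F2) gives $T^i_{A^\rho}=T^i(M)\otimes_\cB A^\rho$. The formulas of
\S\ref{sec:KS} show that these identifications respect $\kappa^0$ and
$\kappa^1$.

Since $\rho$ is centred, $T^2(M)[t^{-1}]$ is supported at the maximal ideal
$(x)$ of $\cB[t^{-1}]$. It is therefore equal to $T^2_{A^\rho}$. So the
obstruction map is injective, by Proposition \ref{prop:inj}.

For the Kodaira--Spencer map it is enough to prove that
\begin{equation}\label{eq:onto}
T^1(M)=\kappa^0D^0(M)+(x)^eT^1(M),
\end{equation}
since $T^1_{A^\rho}/(x)^eT^1_{A^\rho}$ is obtained from
$T^1(M)/(x)^eT^1(M)$ by inverting $t$. We use the sequence
$0\to M\xrightarrow{\,t\,}M\to\kk\to0$. Let $\xi\in T^1(M)$, and write its
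image in $T^1$ as $\kappa^0v+\zeta$ with $\zeta\in\fn^{n-4+e}T^1$. By Lemma
\ref{lem:lift}, $\zeta$ lifts to $(x)^eT^1(M)$. Hence $\kappa^0v$ lifts to
$T^1(M)$. By (F1) and Proposition \ref{prop:inj}, $v$ lifts to $D^0(M)$.
Subtracting these lifts from $\xi$ leaves an element of $tT^1(M)$. Now
$T^1(M)/(x)^eT^1(M)$ is finite over $\kk[[t]]$, so \eqref{eq:onto} follows
from Nakayama's lemma.
\end{proof}

\section{The homogeneous family}\label{sec:homog}

\subsection{Definition}

\begin{construction}\label{con:homog}
Fix $n\ge5$ and $m\ge2n$. Let $P=\kk[[t_{i,k}]]$, where $i\in\ZZ/n$ and
$1\le k\le m$, and put
\[
\deg t_{i,k}=e_{i-1}+e_{i+1}-ke_i .
\]
So $t_{i,k}$ has weight $2-k$. We call a power series homogeneous if all its
monomials have the same degree in $\ZZ^n$. Over $P/\fm^2$, deform the
generator $x_{i-1}x_{i+1}$ of $I$ to
\[
x_{i-1}x_{i+1}-\sum_{k=1}^mt_{i,k}x_i^k,
\]
and leave the other generators unchanged. By Proposition \ref{prop:AC}, the
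Kodaira--Spencer map to $T^1/\fn^mT^1$ is bijective.

Now carry out the proof of Proposition \ref{prop:exist}, starting from
$J_0=\fm^2$. Suppose the ideal $J_q$, the equations and the relations are
homogeneous. Then $\kappa^1$ preserves degrees, so $J_{q+1}$ is homogeneous.
We replace the lifted equations and relations by their homogeneous components
of the appropriate degrees. The result is an $m$-versal deformation over
$R=P/J$, whose ideal $\cI$ is generated by homogeneous lifts $F_{pq}$ of the
monomials $x_px_q$.
\end{construction}

We use this family for the rest of the section. The map
$(J/\fm J)^*\to T^2$ is injective and preserves degrees. So by Proposition
\ref{prop:AC},
\begin{equation}\label{eq:degrees}
\text{$J$ is generated by homogeneous elements with degrees of the form
$e_p+e_q$.}
\end{equation}

Let $\fp\subset P$ be a minimal prime of $J$. Then $\fp$ contains the
homogeneous components of each of its elements. Indeed, the $n$ Euler
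derivations preserve $J$, and hence preserve $\fp$ by Seidenberg's theorem
\cite{Se67}. So each $(\fp+\fm^r)/\fm^r$ is graded, and
$\fp=\bigcap_r(\fp+\fm^r)$.

Write $\ell_i\subset\Spec P$ for the $t_{i,1}$-axis, and put
\[
\fa=(t_{1,1},\dots,t_{n,1}),\qquad L_0=V(\fa).
\]
Thus $L_0=L_\tau$ for the unique dissection $\tau$ of degree $n$.

\begin{lemma}\label{lem:linear}
Let $\tau$ be a dissection of degree $d$.
\begin{enumerate}
\item $L_\tau$ is contained in $\Spec R$ and has codimension $2n-d$.
\item $L_\tau$ contains $\ell_i$ if and only if $i$ is an ear of $\tau$.
\item $L_\tau\subset L_{\tau'}$ only if $\tau=\tau'$.
\item If $L_0$ is a component of $\Spec R$, it is generically non-reduced.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $a$ as in Lemma \ref{lem:dissections}(2), and pair degrees with $a$. The
variable $t_{i,k}$ has value $a_i(c_i(\tau)-k)$, and the generators in
\eqref{eq:degrees} have positive values. So each of their monomials involves
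a variable $t_{i,k}$ with $k<c_i(\tau)$. This gives $L_\tau\subset\Spec R$.
The rest of (1)--(3) follows from the definitions and Lemma
\ref{lem:dissections}.

The generators of $J$ have weight $2$. The $t_{i,1}$ have weight $1$, and no
other variable has positive weight. Hence $J\subset\fa^2$, which gives (4).
\end{proof}

\subsection{Finding an axis}

\begin{proposition}\label{prop:axis}
Every component of $\Spec R$ other than $L_0$ contains some $\ell_i$.
\end{proposition}

\begin{proof}
Let $\fp$ be a minimal prime of $J$. In each homogeneous element of $\fp$,
set $t_{i,k}=0$ for all $k\ge2$. The results are polynomials, and they
generate a $\ZZ^n$-graded ideal
$\mathfrak b\subset\kk[t_{1,1},\dots,t_{n,1}]$.

Suppose $\mathfrak b$ has a zero in $\PP^{n-1}$ over the algebraic closure of
$\kk$. Its zero set is stable under the torus $\mathbb G_m^n$, so it contains
a fixed point. The degrees of the $t_{i,1}$ are distinct, so this is a
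coordinate point. Then $V(\fp)$ contains the corresponding axis.

Otherwise $\mathfrak b$ contains all monomials of some weight $r\ge1$ in the
$t_{i,1}$. Each of them is congruent modulo $\fp$ to a series of weight $r$,
every monomial of which involves a variable $t_{i,k}$ with $k\ge2$. Such a
monomial must also have at least $r$ factors of the form $t_{i,1}$. Therefore
\[
\fa^r\subset\fp+\fm\fa^r .
\]
By Nakayama's lemma $\fa\subset\fp$, that is, $V(\fp)\subset L_0$. As
$L_0\subset\Spec R$, we have $V(\fp)=L_0$.
\end{proof}

\subsection{The family along the axes}
In this subsection $n\ge6$. Let $\sigma$ be a set consisting of one index, or
of two non-adjacent indices. By Lemma \ref{lem:linear}, applied to the
dissection obtained by cutting off the vertices in $\sigma$, the span of the
axes $\ell_i$, $i\in\sigma$, lies in $\Spec R$. So there is an arc
$\rho_\sigma\colon R\to\kk[[t]]$ which sends $t_{i,1}$ to $t$ for
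$i\in\sigma$, and all other variables to zero.

\begin{lemma}\label{lem:contract}
The arc $\rho_\sigma$ is centred, and $A^{\rho_\sigma}$ is the
$(n-|\sigma|)$-vertex over $K$.
\end{lemma}

\begin{proof}
Restrict $F_{pq}$ to the span of the axes. It has weight $2$, so a term not
already fixed at first order would be a constant multiple of
$t_{i,1}t_{j,1}$ with $i,j\in\sigma$. The degree of this monomial has a
negative $i$-th coordinate, so no such term occurs. Hence the equations of
$\cB$ are
\[
x_{i-1}x_{i+1}=tx_i\quad(i\in\sigma),
\]
together with the remaining monomials $x_px_q$. Over $K$ we eliminate $x_i$
for $i\in\sigma$. The monomials $x_px_q$ with $p,q\notin\sigma$ which remain
generate the ideal of the cycle on the complement of $\sigma$. Each of the
others becomes a monomial in at least three distinct variables. It lies in
that ideal, because the cycle has length at least four. The resulting surface
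is a local complete intersection away from the origin, and this persists
under the flat map $K[x]\to\kk[[t,x]][t^{-1}]$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $\rho=\rho_{\{i\}}$. The embedding dimension of $R^\rho$ is
$\dim P^\rho-2$.
\end{lemma}

\begin{proof}
We must show that the linear terms of $J$ along $\ell_i$ span a space of
dimension two. Take a generator as in \eqref{eq:degrees}. Its linear terms
come from monomials $t_{i,1}^{\,b}t_{j,k}$ with $b\ge1$ and $(j,k)\ne(i,1)$.
The degree of such a monomial has no negative coordinate. The $i$-th
coordinate forces $b=1$ and $j=i\pm1$, and then the $j$-th forces $k=1$.

The monomials $t_{i-1,1}t_{i,1}$ and $t_{i,1}t_{i+1,1}$ have different
degrees. So it remains to show that every product $t_{j,1}t_{j+1,1}$ occurs
in some element of $J$. To simplify notation take $j=1$, and suppose it does
not. Then there is a map $R\to\kk[u,v]/(u^2,v^2)$ with $t_{1,1}\mapsto u$,
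$t_{2,1}\mapsto v$, and all other variables sent to zero. The monomial $uv$
has degree $e_0+e_3$. So for some $\gamma\in\kk$ the induced deformation
satisfies
\[
x_0x_2=ux_1,\qquad x_1x_3=vx_2,\qquad x_0x_3=\gamma uv,\qquad x_0x_4=0 .
\]
The last equation uses $n\ge6$. It follows that
\[
uvx_1=x_0x_1x_3=\gamma uvx_1,\qquad 0=x_0x_3x_4=\gamma uvx_4 .
\]
By flatness $uvx_1$ and $uvx_4$ are non-zero. So $\gamma=1$ and $\gamma=0$, a
contradiction.
\end{proof}

\subsection{Cones over elliptic curves}
We use the following results of Pinkham \cite{P74} and M\'erindol \cite{M82};
see also \cite[\S6]{LW86}. Let $X$ be the cone over a complex elliptic normal
curve of degree $n\ge5$. Then $T^1_X$ is concentrated in degrees $-1$ and
$0$. If $n\le9$, every irreducible component of the semiuniversal base of $X$
is a smoothing component. That base is non-singular at points with smooth
fibre, so for $n\le9$ it is generically reduced.

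The statement on $T^1_X$, and the generic reducedness, hold for a genus one
normal curve over any field of characteristic zero. Indeed, the curve is
defined over a finitely generated field, which embeds in $\mathbb C$.
Extending the ground field changes the formal semiuniversal base by a
faithfully flat regular homomorphism.

\begin{proposition}\label{prop:nine}
If $6\le n\le9$, then $L_0$ is not a component of $\Spec R$.
\end{proposition}

\begin{proof}
Let $\rho$ be the arc in $L_0$ which sends every $t_{i,2}$ to $t$, and all
other variables to zero. The $t_{i,2}$ have weight zero. So the
$\rho(F_{pq})$ are quadratic forms over $\kk[[t]]$, and they define a flat
deformation of the cycle of $n$ lines in $\PP^{n-1}$. At the $i$-th node it
is given modulo $t^2$ by $x_{i-1}x_{i+1}=tx_i^2$. Hence the generic fibre is
smooth. Its homogeneous coordinate ring is Cohen--Macaulay with the same
Hilbert function as $\kk[x]/I$. So it is a genus one normal curve of degree
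$n$, and $A^\rho$ is the cone over it. In particular $\rho$ is centred.

We have $(x)^2T^1_{A^\rho}=0$. By Proposition \ref{prop:open}, the
deformation over $R^\rho$ is therefore formally versal. So $R^\rho$ is a
power series ring over the semiuniversal base, and is generically reduced. By
(F4), every component of $\Spec R$ containing the arc is generically reduced.
Now apply Lemma \ref{lem:linear}(4).
\end{proof}

\section{The components}\label{sec:proofs}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:linear}}
The first two assertions of Theorem \ref{thm:main} follow from Propositions
\ref{prop:exist} and \ref{prop:unique}. Adjoining variables preserves the set
of components, their codimensions and their generic reducedness. So it is
enough to find the components for the family of Construction \ref{con:homog}.

We use induction on $n$, over all fields of characteristic zero at once. For
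$n=4,5$ we have $T^2=0$, so every $m$-versal base is a power series ring.
This proves both theorems for $n=5$. Let $n\ge6$. By Lemma \ref{lem:contract}
and Proposition \ref{prop:open}, each $R^{\rho_\sigma}$ is the base of an
$(n+4)$-versal deformation of the $(n-|\sigma|)$-vertex over $K$. So its
components are known.

\medskip
\emph{Step I. The components through one axis.}
Apply the induction hypothesis to $R^{\rho_{\{i\}}}$. By Lemma \ref{lem:two},
the codimensions of its components in $\Spec P^{\rho_{\{i\}}}$ exceed those
given by Theorem \ref{thm:main} by two. So (F4) gives the following
description of the components of $\Spec R$ which contain $\ell_i$.
\begin{itemize}
\item Exactly one is generically reduced. Call it $S_i$. It has codimension
$2n-10$.
\item Each of the others has codimension $2n-d$ for some $d$ with
$10\le d\le n-1$. For given $d$, their number is at most the number of
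dissections of the $(n-1)$-gon of degree $d$.
\end{itemize}

\medskip
\emph{Step II. The $S_i$ coincide.}
Let $i,j$ be distinct and non-adjacent. The base $R^{\rho_{\{i,j\}}}$ has a
generically reduced component. By (F4), some generically reduced component
$V(\fp)$ of $\Spec R$ contains the arc $\rho_{\{i,j\}}$. The degrees of
$t_{i,1}$ and $t_{j,1}$ are linearly independent. So a homogeneous element of
$\fp$ restricts, on the plane spanned by $\ell_i$ and $\ell_j$, to a multiple
of a single monomial. This vanishes on the arc, and is therefore zero. Thus
$V(\fp)$ contains the plane, and $S_i=V(\fp)=S_j$.

The graph of non-adjacent pairs in $\ZZ/n$ is connected. So all the $S_i$ are
one component $S$, which contains every $\ell_i$. No dissection has every
vertex as an ear, so $S$ is not any $L_\tau$.

\medskip
\emph{Step III. The other components through an axis.}
Fix $i$. We show, by descending induction on $d$ with $10\le d\le n-1$, that
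the components other than $S$ which contain $\ell_i$ and have codimension
$2n-d$ are the $L_\tau$ for which $\tau$ has degree $d$ and ear $i$.

Let $\tau$ be such a dissection, and let $Z$ be a component containing
$L_\tau$. Then $Z\supset\ell_i$. If $Z\ne L_\tau$, then $Z$ has codimension
$2n-d'$ with $d'>d\ge10$. So $Z\ne S$, and by Step I and induction
$Z=L_{\tau'}$ for some $\tau'\ne\tau$. This contradicts Lemma
\ref{lem:linear}(3). Hence $L_\tau$ is a component, and it is not $S$. These
$\tau$ correspond bijectively to the dissections of the $(n-1)$-gon of degree
$d$. By the bound in Step I, there are no further components of this kind.

\medskip
\emph{Step IV. The remaining component.}
Every dissection of degree less than $n$ has an ear. So by Proposition
\ref{prop:axis} and Steps I--III, the components other than $L_0$ are $S$ and
the $L_\tau$ with $10\le\deg\tau\le n-1$. All of them except $S$ are
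generically non-reduced.

If $n\le9$, then $L_0$ is not a component, by Proposition \ref{prop:nine}.
Let $n\ge10$. Then $L_0$ has codimension $n\le2n-10$ and is different from
$S$, so it is not contained in $S$. It is not contained in any other
$L_\tau$, by Lemma \ref{lem:linear}(3). Hence it is a component, and it is
generically non-reduced by Lemma \ref{lem:linear}(4).

This proves Theorem \ref{thm:linear}. The numbers in Theorem \ref{thm:main}
follow from Lemma \ref{lem:dissections}(4) and the identity
$\sum_{d=10}^n\binom{2n-d-1}{n-1}=\binom{2n-10}{n}$. \qed

\subsection{Proof of Theorem \ref{thm:smoothing}}
(1) Suppose a local homomorphism $R\to R_1$, with kernel $\fp$, induces a
smoothing. Let $Q$ be the quotient of $\cA$ by the $(n-2)$-nd Fitting ideal
of $\cI/\cI^2$. Its support is the locus where $\cI$ cannot be generated by
$n-2$ elements. The formation of $Q$ commutes with base change, because $\cA$
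is flat. Since $\VV_n$ is a local complete intersection away from the origin,
$Q/\fm Q$ has finite length. So $Q$ is a finite $R$-module.

By the Jacobian criterion, the generic fibre of the smoothing is locally cut
out by $n-2$ equations. So $Q\otimes_R\operatorname{Frac}(R_1)=0$, and hence
$Q_\fp=0$. The fibre over $\fp$ has codimension $n-2$, so it is locally cut
out by a regular sequence. By Corollary \ref{cor:regular}, $R_\fp$ is
regular. Thus $\fp$ lies on exactly one component, and this component is
generically reduced. By Theorem \ref{thm:main} it is $S$.

(2) Glue the given smoothings, and apply Proposition \ref{prop:exist}. They
are then all induced from one $m$-versal deformation. By (1), they are all
induced from its restriction to $S$, taken with the reduced structure. \qed

\end{document}
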